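\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem*{problem}{Open Problem}

\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Sat}{\operatorname{Sat}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Conjugation-invariant norms on groups of leaf-preserving diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent For any smooth foliation with leaves of dimension at least
three, the identity component of the group of compactly supported
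leaf-preserving diffeomorphisms is uniformly perfect. It is bounded
if the manifold is closed, and uniformly simple if the foliation is
minimal. The codimension, the holonomy and the topology of the leaves
are arbitrary.
\end{abstract}

\section{Introduction and main results}

\subsection{The phenomenon}

By a {\it norm} on a group we mean the distance to the identity in a
bi-invariant metric. A norm is {\it fine} if it takes arbitrarily
small positive values. Following Burago, Ivanov and Polterovich
\cite{BIP}, we call a group {\it bounded} if all its norms are
bounded, and {\it meager} if in addition none of them is fine. They
discovered that the identity component $\Diff_0(M)$ of the
diffeomorphism group is meager for spheres and for closed
three-manifolds.

The theme of this paper is that {\it boundedness does not depend on
transitivity, nor on the topology of the orbits: three directions in
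which points can move freely are enough.} We prove this for the
groups which move points along the leaves of a foliation. For leaves
of dimension at least three we determine exactly when such a group is
bounded, when it is meager, and when it is uniformly simple.

\subsection{The setting}

Let $M$ be a manifold without boundary of dimension $n=p+q$, and let
$\cF$ be a foliation of $M$ with $p$-dimensional leaves. For
$C\subset M$ denote by $G(C)$ the group of time-one maps of
time-dependent vector fields which are tangent to $\cF$ and vanish
outside a compact subset of $C$. Put $G=G(M)$. Note that
$\phi\, G(C)\phi^{-1}=G(\phi C)$ for $\phi\in G$. The union of the
leaves meeting $C$ is denoted by $\Sat(C)$, and $C$ is {\it
saturated} if $C=\Sat(C)$. A foliation is {\it minimal} if every leaf
is dense.

\medskip
\noindent{\bf Convention: Everything is $C^\infty$-smooth. Unless
stated otherwise, $p\geq 3$.}

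\medskip
For $g\in G$ consider the open saturated set
$$M_g=\Sat\{x\in M : g(x)\neq x\}\;.$$
Every product of conjugates of $g^{\pm1}$ is the identity outside
$M_g$. Our main result is a converse with a universal bound.

\subsection{Norms on leaf-preserving groups}

\begin{thm}[Main Theorem]\label{thm-main}
Let $\cF$ be any foliation of an $n$-manifold with leaves of
dimension at least three.
\begin{itemize}
\item[(i)] Every element of $G$ is a product of at most $6n^2$
commutators.
\item[(ii)] For every $g\in G$, every element of $G(M_g)$ is a
product of at most $128\,n^4$ conjugates of $g$ and $g^{-1}$.
\end{itemize}
\end{thm}

\noindent In particular $G$ carries no unbounded quasi-morphisms, and
every norm $\nu$ on $G$ satisfies
\begin{equation}\label{eq-norm}
\nu(f)\leq 128\,n^4\,\nu(g)\qquad\text{for all } f\in G(M_g)\;.
\end{equation}
This turns questions on norms into questions on the space of leaves.
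Recall that a group is {\it uniformly simple} if for some $N$ and
every $g\neq1$, each element is a product of at most $N$ conjugates
of $g^{\pm1}$.

\begin{thm}\label{thm-class}
Under the same assumption:
\begin{itemize}
\item[(i)] $G$ is bounded if and only if some compact set meets every
leaf. In particular, $G$ is bounded whenever $M$ is closed.
\item[(ii)] $G$ has no fine norm if and only if there are finitely
many open saturated sets, with dense union, on each of which $\cF$ is
minimal.
\item[(iii)] $G$ is uniformly simple if and only if $\cF$ is minimal.
\end{itemize}
\end{thm}

\subsubsection{Earlier work}

Consider first the case of a single leaf, $q=0$. The results of
\cite{BIP} were extended by Tsuboi \cite{Ts-odd,Ts-simple,Ts-even} to
all closed manifolds of dimension other than $2$ and $4$, and by
Fukui, Rybicki and Yagasaki \cite{FRY} to many open ones. Bowden,
Hensel and Webb \cite{BHW} showed that $\Diff_0$ of a closed
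orientable surface of positive genus carries unbounded
quasi-morphisms. Our argument makes no distinction between dimensions
$p\geq3$, so it covers four-manifolds as well. Our subject, however,
is positive codimension, and we claim no priority for $q=0$.

For a general foliation, $G$ is perfect by a theorem of Rybicki
\cite{Ry} and Tsuboi \cite{Ts-fol}. It is simple exactly for minimal
foliations \cite{Fu-simple,Ry-simple}. The uniform estimates in the
literature concern special foliations. The closest one is due to
Fukui \cite{Fu}, who proved uniform perfectness for the foliation of
$S^1\times S^p$ by spheres, $p\geq2$. Fukui and Yagasaki \cite{FY}
studied boundedness for bundles over the circle. Haller, Rybicki and
Teichmann \cite{HRT} showed that diffeomorphisms close to the
identity are products of commutators which depend smoothly on them.

The proofs in \cite{BIP,Ts-odd,Ts-even} move a skeleton by the given
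isotopy and remove its crossings with a dual skeleton. For a
foliation the crossings come in $q$-parameter families, and a leaf
may return to the same place infinitely often. We do not remove
crossings. Instead we show that each point of a set of codimension
two drags along only a one-dimensional set, and we distribute these
sets among $n-1$ factors (Lemma \ref{lem-fund}).

\subsubsection{Examples and problems}

\begin{example}{\bf Families of diffeomorphisms.}
For a fiber bundle with compact base and connected fiber of dimension
at least three, the group $G$ of vertical diffeomorphisms is bounded.
If $B$ and $F$ are closed and $\dim F\geq3$, Theorem \ref{thm-main}
says that every null-homotopic smooth map $B\to\Diff_0(F)$ is a
product of at most $6(\dim B+\dim F)^2$ commutators of such maps.
\end{example}

\begin{example}{\bf Linear foliations.}
For a linear foliation of $\T^n$ with dense leaves of dimension at
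least three, $G$ is meager and uniformly simple. Let $g\neq 1$ be
supported in a ball and let $f\neq1$ be a translation along the
leaves. Since $f$ has no fixed points, writing it as a product of $N$
conjugates of $g^{\pm1}$ gives a cover of $\T^n$ by $N$ balls. Hence
$N\geq n+1$. Thus the bound in Theorem \ref{thm-main}(ii) has to grow
with $n$, even for $p=3$.
\end{example}

\begin{example}{\bf Low-dimensional leaves.}
The assumption $p\geq3$ cannot be dropped. If $p=2$ and some leaf
$\Sigma$ is a closed orientable surface of positive genus, then $G$
surjects onto $\Diff_0(\Sigma)$. By \cite{BHW} it is neither bounded
nor uniformly perfect. For $p=1$, uniform perfectness fails for
foliations of $\T^2$ with a closed leaf \cite{Fu}.
\end{example}

\begin{problem}
For which foliations by surfaces is $G$ bounded?
\end{problem}

\begin{problem}
Can the bound in Theorem \ref{thm-main}(i) be made independent of
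$n$, and the one in (ii) linear in $n$?
\end{problem}

\medskip
\noindent{\sc Organization of the paper:} Section \ref{sec-alg}
collects the tools on displacement and fragmentation. In Section
\ref{sub-boxes} we treat diffeomorphisms supported in foliation
charts. In Section \ref{sub-triang} we displace complements of
suitable sets of codimension two. In Section \ref{sub-general} we
state the Fundamental Lemma, deduce both theorems, and finally prove
the lemma.

\section{Algebraic tools: displacement and fragmentation}\label{sec-alg}

\subsection{Wandering sets}

We use the theorem of Rybicki and Tsuboi \cite{Ry,Ts-fol} in the
following form: {\it for every open $U\subset M$ the group $G(U)$ is
perfect.} An open set $U$ is {\it wandering} for $\theta\in G$ if
$\theta^i(U)\cap U=\emptyset$ for all $i\geq1$. The next lemma is a
version of the displacement technique of \cite[Section 2]{BIP}. We
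write $[a,b]=aba^{-1}b^{-1}$.

\begin{lemma}\label{lem-disp}
\begin{itemize}
\item[(i)] If $g\in G$ and $g(W)\cap W=\emptyset$, then a commutator
of two elements of $G(W)$ is a product of four conjugates of
$g^{\pm1}$.
\item[(ii)] Let $U\subset O$ be open sets with $U$ wandering for
$\theta\in G(O)$. Then each $h\in G(U)$ is a product of two
commutators in $G(O)$, and also a product of eight conjugates of
$\theta^{\pm1}$.
\end{itemize}
\end{lemma}

\begin{proof}
For $a,b\in G(W)$ we have $[a,b]=[[a,g],b]$, which gives (i). For
(ii), write $h=c_1\cdots c_k$ with $c_i=[a_i,b_i]$ and
$a_i,b_i\in G(U)$. Put $x^{(i)}=\theta^{2i}x\theta^{-2i}$ and
$$\phi=\prod_{i=1}^k(c_i\cdots c_k)^{(i-1)},\qquad
a=\prod_{i=1}^k a_i^{(i)},\qquad b=\prod_{i=1}^k b_i^{(i)}\;.$$
Computing separately on each of the disjoint sets $\theta^{2i}(U)$,
we get $h=[\phi,\theta^2]\,[a,b]$. The first commutator is a product
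of four conjugates of $\theta^{\pm1}$. So is the second, by (i) with
$W=\bigcup_i\theta^{2i}(U)$.
\end{proof}

A {\it box} is an open subset of $M$ with coordinates $(u,v)$
identifying it with $\R^p\times\R^q$, so that $\cF$ is given by the
{\it plaques} $\{v=\mathrm{const}\}$.

\begin{example}\label{ex-box}
Let $O$ be a finite disjoint union of subsets of boxes of the form
$\R^p\times V$, with $V\subset\R^q$ open. Every relatively compact
open subset of $O$ is wandering for a time-one map of a large
multiple of $\partial/\partial u_1$, cut off far away. Hence every
element of $G(O)$ is a product of two commutators in $G(O)$.
\end{example}

\subsection{Splitting an isotopy}

Fix a complete Riemannian metric on $M$. The induced metrics on the
leaves are then complete. Let $C^{+r}$ denote the set of points
joined to $C$ by a path of length at most $r$ in a leaf. If $C$ is
compact then so is $C^{+r}$, being the image of a compact set under
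the leafwise exponential map. An element of $G(C)$ is {\it
$\eps$-small in $G(C)$} if the vector field in the definition of
$G(C)$ can be chosen of length at most $\eps$ everywhere.

\begin{lemma}\label{lem-split}
Let $f$ be $r$-small in $G(C)$, and let $W_0,\dots,W_k$ be open sets
covering $C$. Then $f=f_0\cdots f_k$ with
$f_j\in G(C\cap W_j^{+r})$.
\end{lemma}

\begin{proof}
Let $X_t$ be the field generating $f$. Choose smooth functions
$\chi_j\geq0$ supported in $W_j$ whose sum is $1$ on the support of
$X$. Let $F^j_t$ be the flow of $(\chi_0+\dots+\chi_j)X_t$, and let
$F^{-1}_t$ stand for the identity. The isotopy $(F^{j-1}_t)^{-1}F^j_t$
is generated by the pull-back of $\chi_jX_t$ under $F_t^{j-1}$. The
latter map preserves the support of $X$ and moves points along leaves
by at most $r$. So we can take $f_j=(F^{j-1}_1)^{-1}F^j_1$.
\end{proof}

We shall use the standard cover of $\R^d$ by $d+1$ families of
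disjoint cubes
\begin{equation}\label{eq-cubes}
\delta\Big(z+\frac{j}{d+1}(1,\dots,1)+[\eta,1-\eta]^d\Big),\qquad
z\in\Z^d\;,
\end{equation}
where $j=0,\dots,d$ numbers the family and $\eta=1/(4d+4)$. The
interiors of these cubes cover $\R^d$, because each coordinate of a
point rules out at most one value of $j$.

\begin{lemma}\label{lem-frag}
For every compact $\Omega\subset M$ there is $\eps>0$ such that each
$\eps$-small element of $G(\Omega)$ lies in
$G(B_1)\cdots G(B_{2n+2})$, where each $B_j$ is a finite disjoint
union of boxes.
\end{lemma}

\begin{proof}
By Lemma \ref{lem-split} it suffices to cover $\Omega$ by such sets
$B_j$. Embed $M$ in $\R^{2n+1}$ and take the cubes \eqref{eq-cubes}
with small $\delta$. The intersection of $\Omega$ with a cube lies in
a fixed compact part of one of finitely many fixed boxes, and has
diameter $O(\delta)$ there. On this scale the embedding is affine up
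to $O(\delta^2)$. So the convex hull of the intersection, taken in the
box, lies within $O(\delta^2)$ of the cube. Hulls coming from one
family are therefore disjoint. Enclose them in the interiors of
disjoint smooth convex bodies. Such an interior is itself a box:
choose a smooth section of its projection to $\R^q$ and rescale the
fibers radially.
\end{proof}

\section{Topological arguments}

\subsection{Boxes}\label{sub-boxes}

A {\it disc} is a set of the form $\{u\}\times(\text{closed ball})$
in some box. A finite union of discs meets each leaf in a set which
is closed and discrete in the leaf topology.

\begin{lemma}\label{lem-box}
Let $g\in G$ and let $B\subset M_g$ be a finite disjoint union of
boxes. Every $h\in G(B)$ is a product of at most $8(q+1)$ conjugates
of $g^{\pm1}$.
\end{lemma}

\begin{proof}
In each box of $B$ take a disc $\{0\}\times D$ such that $\Int D$
contains the $v$-coordinates of the support of the field generating
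$h$. Let $T$ be the union of these discs.

\medskip\noindent{\sc Step 1:} {\it There is a finite disjoint union
of discs $Z$, disjoint from $T$ and from $g(Z)$, whose interiors meet
every leaf through $T$.}

Choose finitely many boxes, each disjoint from its image under $g$,
so that every leaf through $T$ contains a plaque with $|v|<1$ of one
of them. Treat these boxes in turn. In the current box we must avoid
$T$, the discs already chosen, and their images under $g^{\pm1}$.
This compact set contains no plaque. So each plaque meets the interior
of a small disc $\{u\}\times D'$ avoiding it. Finitely many of these
discs suffice for $|v|\leq1$. Moving them slightly, we make their
$u$-coordinates distinct. This gives $Z$.

Fix an open set $W\supset Z$ with $g(W)\cap W=\emptyset$.

\medskip\noindent{\sc Step 2:} Join each $x\in T$ to an interior
point of $Z$ by an embedded arc in its leaf which meets $T\cup Z$
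only at the endpoints. A thin neighborhood of the arc is a box $Q_x$
in which
$$T\cap Q_x\subset\{u'\}\times\R^q,\qquad Z\cap Q_x=\{u''\}\times\R^q$$
for some $u'\neq u''$. Using \eqref{eq-cubes} with $d=q$, cover $T$
by the relative interiors of sets $T_0,\dots,T_q\subset T$, each of
which is a finite disjoint union of compact pieces lying in the boxes
$Q_x$.

We claim that each $T_j$ lies in the image of $W$ under an element of
$G$. Let $D_1,D_2,\dots$ be the pieces of $T_j$. Suppose that such an
image $W'$ contains $Z\cup D_1\cup\dots\cup D_{i-1}$. In a box
$Q_x\supset D_i$, slide $D_i$ along the plaques until it is so close
to $Z$ that it lies in $W'$. Do this by an isotopy supported away from
$Z$ and over a small neighborhood of the projection of $D_i$ to
$\R^q$. The resulting $\psi\in G$ fixes
$Z\cup D_1\cup\dots\cup D_{i-1}$ pointwise. So $\psi^{-1}(W')$
contains this set and $D_i$. The claim follows by induction.

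\medskip\noindent{\sc Step 3:} Apply Lemma \ref{lem-split} to the
foliated manifold $B$. We get $h=h_0\cdots h_q$ with
$h_j\in G(\R^p\times\Int T_j)$. By Example \ref{ex-box}, $h_j$ is a
product of two commutators in this group. Contracting the plaques, we
conjugate the four elements involved simultaneously into an
arbitrarily small neighborhood of $T_j$. By Step 2 we can conjugate
them further into $G(W)$. Lemma \ref{lem-disp}(i) completes the proof.
\end{proof}

\subsection{Triangulations}\label{sub-triang}

For a subset $S$ of a manifold we write $\dim S\leq d$ if $S$ is
covered by the images of countably many smooth maps from manifolds of
dimension at most $d$. For $d<0$ this means that $S$ is empty. The
leafwise exponential map shows that $\dim S\leq d$ implies
$\dim\Sat(S)\leq d+p$.

The word {\it generic} refers to the parametric transversality
theorem. Suppose that a system of $c$ smooth equations on a
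$d$-manifold depends on a parameter in an open subset of a Fr\'echet
space, and is submersive in the point and the parameter jointly. Then
for a residual set of parameters its solutions form a manifold of
dimension $d-c$. Countably many systems can be treated at once.

\begin{defin}
A compact set $K\subset M$ is {\it thin} if it is covered by
countably many submanifolds $S$ such that $\dim S\leq n-2$ and
$T_xS+T_x\cF=T_xM$ for all $x\in S$.
\end{defin}

Smooth triangulations are understood in the sense of Whitehead
\cite{Mu}. Thus closed simplices are smoothly embedded, and the
tangent cones of two simplices at a common point meet only in the
tangent cone of their common face. An $n$-simplex $\sigma$ is in
{\it general position} if, for every $x\in\sigma$, the plane $T_x\cF$
is complementary to each $q$-plane in $T_x\sigma$ which is parallel,
in the affine structure of $\sigma$, to a $q$-face. Thurston's
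jiggling lemma \cite{Th} (see also \cite{Fo}) states that {\it there
are arbitrarily fine smooth triangulations in which all $n$-simplices
meeting a given compact set are in general position.}

By a {\it complex} we mean a finite union $P$ of $n$-simplices of a
smooth triangulation, each in general position and each contained in
a box whose plaques have diameter at most $1$ in the leaves. Every
compact set lies in the interior of a complex, and a $C^1$-small
diffeomorphism of $M$ takes a complex to a complex. Write $P^{(k)}$
for the $k$-skeleton.

\subsubsection{The exceptional set}

Away from $P^{(q-1)}$, the skeleton $P^{(q+1)}$ meets the leaves in
graphs. We want to push these graphs off themselves along a compactly
supported vector field $V$ tangent to $\cF$.

For a $(q+1)$-simplex $\sigma$ and $x\in\sigma$, let
$\ell_\sigma(x)$ be the line $T_x\sigma\cap T_x\cF$. If $x$ is
interior to a $q$-face of $\sigma$, let $e_\sigma(x)$ be the unit
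vector of this line pointing into $\sigma$. Distinct simplices give
distinct vectors. The {\it exceptional set} $E=E(P,V)$ consists of
\begin{itemize}
\item all points of $P^{(q-1)}$;
\item points $x$ of a $(q+1)$-simplex $\sigma$ with
$V(x)\in\ell_\sigma(x)$;
\item interior points $x$ of a common $q$-face of two
$(q+1)$-simplices $\sigma\neq\sigma'$ with
$V(x)=s\,e_{\sigma'}(x)-r\,e_\sigma(x)$ for some $r,s\geq0$.
\end{itemize}
Locally uniformly in $x$ we have, for some $c>0$,
\begin{equation}\label{eq-cone}
|s\,e_{\sigma'}(x)-r\,e_\sigma(x)|\geq c(r+s)\qquad (r,s\geq0)\;.
\end{equation}
Hence $E$ is compact.

\begin{lemma}\label{lem-leaf}
For every compact $C\subset M$ there are pairs $(P_j,V_j)$,
$j=0,\dots,q$, with $C\subset P_j$, such that no leaf meets all the
sets $E_j=E(P_j,V_j)$.
\end{lemma}

\begin{proof}
Let $S_j$ be the union of the leaves meeting each of
$E_0,\dots,E_{j-1}$, with $S_0=M$. Assume inductively that
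$\dim S_j\leq n-j$. Take a complex containing $C$ in its interior and
move it by a generic small diffeomorphism of $M$. We get a complex
$P_j$ whose open simplices are transverse to the maps covering $S_j$.
For every open $k$-simplex $\sigma$, the set $\sigma\cap S_j$ then has
dimension at most $k-j$ as a subset of $\sigma$.

Next choose $V_j$ generic. On $S_j$, the second condition in the
definition of $E$ consists of $p$ equations in at most $(q+1-j)+1$
unknowns. The third consists of $p$ equations in at most $(q-j)+2$
unknowns. Since $p\geq3$, we obtain
$$\dim(E_j\cap S_j)\leq q-1-j\;.$$
So $S_{j+1}=\Sat(E_j\cap S_j)$ has dimension at most $n-j-1$, and the
induction continues. For $j=q$ the inequality says that
$E_q\cap S_q=\emptyset$.
\end{proof}

\begin{lemma}\label{lem-skel}
Let $A\subset P^{(q+1)}\setminus E$ be compact and let $\eps>0$. Then
$A$ has a neighborhood $U$ which is wandering for an $\eps$-small
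element $\theta$ of $G(\operatorname{supp}V)$.
\end{lemma}

\begin{proof}
Let $\phi_t$ be the flow of $V$. We first show that
$\phi_t(A)\cap A=\emptyset$ for all small $t>0$. Otherwise there are
points $a_i\in A$ and $b_i=\phi_{t_i}(a_i)\in A$ with $t_i\to0^+$. We
may assume that they converge to $x\in A$, and that $a_i\in\sigma$,
$b_i\in\sigma'$ for fixed $(q+1)$-simplices. Note that $V(x)\neq0$. In
a box around $x$, the points $a_i,b_i$ lie in one plaque, and the
direction of $b_i-a_i$ tends to that of $V(x)$.

If $\sigma=\sigma'$, the limit direction is tangent both to $\sigma$
and to $\cF$, so $x\in E$. If $\sigma\neq\sigma'$, then $x$ is
interior to their common $q$-face, since $x\notin P^{(q-1)}$. Let
$c_i\to x$ be the point of this face in the plaque of $a_i$. Then
$$a_i-c_i=r_ie_\sigma(x)+o(r_i),\qquad
b_i-c_i=s_ie_{\sigma'}(x)+o(s_i)$$
with $r_i,s_i\geq0$. By \eqref{eq-cone} we again get $x\in E$. Both
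cases are impossible.

So for small $\tau>0$ there is a relatively compact neighborhood $U$
of $A$ with $\phi_t(\overline U)\cap\overline U=\emptyset$ for
$\tau\leq t\leq3\tau$. Choose a smooth function $\chi:M\to[0,1]$ which
equals $1$ on $\bigcup_{0\leq t\leq\tau}\phi_t(\overline U)$ and
vanishes on $\phi_{3\tau}(\overline U)$. Let $\theta$ be the
time-$\tau$ map of $\chi V$. For $x\in U$ and $i\geq1$ we have
$\theta^i(x)=\phi_t(x)$ with $\tau\leq t<3\tau$, so
$\theta^i(x)\notin U$. Finally, $\theta$ is $\eps$-small if $\tau$ is
small.
\end{proof}

\subsubsection{Pushing towards the skeleton}

The next two statements give a leafwise version of the radial
projections onto skeleta familiar from Federer and Fleming \cite{FF}.

\begin{lemma}\label{lem-convex}
Let $\sigma$ be a simplex of $P$ of dimension $k>q$, with barycentric
coordinates $\beta_0,\dots,\beta_k$. For large $\lambda$, all leafwise
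critical points of the function $H=\sum_i\beta_i^{-\lambda}$ on the
open simplex are non-degenerate leafwise minima.
\end{lemma}

\begin{proof}
The leaves induced on $\sigma$ have dimension $l=k-q$. All
differentials and covariant Hessians below are taken along them. By
general position any $l$ of the covectors $d\beta_i$ form a basis,
uniformly on the compact simplex $\sigma$.

Put $w_i=\beta_i^{-\lambda-1}$. At a critical point
$\sum w_i\,d\beta_i=0$. Order the coordinates so that
$w_0\geq w_1\geq\cdots$ there. Moving the terms with $i\geq l$ to the
other side, we see that $w_l\geq c\,w_0$. Here and below the positive
constants depend neither on the point nor on $\lambda$. Since
$\beta_i\leq1$, for a unit vector $\xi$ tangent to the leaf we get
\begin{align*}
\lambda^{-1}\Hess H(\xi,\xi)&=\sum_i w_i\Big(\frac{\lambda+1}{\beta_i}\,
d\beta_i(\xi)^2-\Hess\beta_i(\xi,\xi)\Big)\\
&\geq w_0\big(c'(\lambda+1)-c''\big)\;.
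\end{align*}
This is positive for large $\lambda$.
\end{proof}

\begin{prop}\label{prop-push}
Let $Y\subset P$ be compact with $Y^{+n}\cap E=\emptyset$, and let
$\eps>0$. There exist a thin set $K$ and an open set $U$, wandering
for an $\eps$-small element of $G(\operatorname{supp}V)$, such that
every element of $G(Y\setminus K)$ is conjugate in $G$ to an element
of $G(U)$.
\end{prop}

\begin{proof}
Take $U$ from Lemma \ref{lem-skel} for $A=P^{(q+1)}\cap Y^{+n}$. Then
$N_{q+1}=U\cup(M\setminus Y^{+n})$ is an open neighborhood of
$P^{(q+1)}$. For $k=q+2,\dots,n$ we construct an open neighborhood
$N_k$ of $P^{(k)}$, a thin set $Z_k$ and an open embedding
$\iota_k:M\setminus Z_k\to M$ such that:
\begin{itemize}
\item[(a)] $\iota_k(N_k\setminus Z_k)\subset N_{k-1}$;
\item[(b)] $\iota_k$ moves points along leaves by at most $1$, and on
each compact subset of its domain it agrees with an element of $G$.
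\end{itemize}

Let $\sigma$ be an open $k$-simplex and let $H$ be the positive proper
function from Lemma \ref{lem-convex}. Its leafwise critical points
form a closed $q$-dimensional submanifold $Z_\sigma\subset\sigma$
transverse to $\cF$. Choose $a$ so that $\{H\geq a\}\subset N_{k-1}$.
The leafwise normal exponential map provides a tube
$\{H<a+2\}\times\R^{n-k}\subset M$ whose fibers lie in leaves. Thus
$\cF$ on the tube is pulled back from $\sigma$. Take the tubes so
narrow that they are disjoint from one another and from $P^{(k-1)}$,
and each lies in a box with plaques of diameter at most $1$.

Let $Z_k$ be the union, over all tubes, of the sets
$$(Z_\sigma\cap\{H\leq a+1\})\times\{|w|\leq1\}\;,$$
where $w$ is the coordinate in $\R^{n-k}$. It is thin because
$q+n-k\leq n-2$. On $M\setminus Z_k$ consider the vector field which
vanishes outside the tubes and in a tube equals
$$\chi(H)\,\chi'(w)\,\frac{\nabla H}{|\nabla H|^2}\;.$$
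Here $\nabla$ is the leafwise gradient in $\sigma$. The cut-off
function $\chi\geq 0$ equals $1$ for $H\leq a$ and is supported in
$\{H<a+1\}$, while $\chi'\geq 0$ equals $1$ near $0$ and is supported
in $\{|w|<1\}$.

The function $H$ does not decrease along orbits, and $Z_\sigma$
consists of non-degenerate leafwise minima. So forward orbits cannot
approach $Z_k$, and the flow exists for all positive times. Let
$\iota_k$ be its time-$a$ map. Cutting off the field outside the track
of a given compact set, we get (b).

If $H\leq a+1$ and $w$ is small, the image of the point under
$\iota_k$ lies in $\{a\leq H\leq a+1\}\times\{w\}\subset N_{k-1}$.
The remaining points of $P^{(k)}$ lie in $N_{k-1}$, and $\iota_k$ is
the identity near them. Hence the interior $N_k$ of
$Z_k\cup\iota_k^{-1}(N_{k-1})$ contains $P^{(k)}$. It satisfies (a).

Now let $K$ be the set of points of $Y$ at which
$\iota=\iota_{q+2}\circ\dots\circ\iota_n$ is undefined. It is compact,
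and is covered by the preimages of the sets $Z_k$ under
leaf-preserving open embeddings. So it is thin. Since
$Y\subset P\subset N_n$, we have
$\iota(Y\setminus K)\subset N_{q+1}\cap Y^{+n}\subset U$. By (b), each
compact subset of $Y\setminus K$ is taken into $U$ by an element of
$G$.
\end{proof}

\subsection{Arbitrary diffeomorphisms}\label{sub-general}

It remains to move supports off a thin set. The following statement
plays the role which the Fundamental Lemma of \cite{BIP} plays for
graphs in three-manifolds.

\begin{lemma}[Fundamental Lemma]\label{lem-fund}
Let $K\subset M$ be thin, let $O\subset M$ be open and let $\eps>0$.
Every $f\in G(O)$ can be written as
$$f=e\,a_1\cdots a_n\;,\qquad a_j\in G(O\setminus\gamma_j(K))\;,$$
where $e$ is $\eps$-small in $G(O)$ and each $\gamma_j$ is
$\eps$-small in $G$.
\end{lemma}

\noindent We first derive the theorems from it.

\medskip
\noindent{\bf Proof of Theorem \ref{thm-main}:} Let $f\in G$. Choose a
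relatively compact open set $O$ and a number $r$ such that $f$ is
$r$-small in $G(O)$. Take the pairs $(P_j,V_j)$ from Lemma
\ref{lem-leaf} for $C=\overline O^{\,+1}$. Let $\Omega$ be the union
of $\overline O$ and the supports of the $V_j$, and take $\eps\leq1$
from Lemma \ref{lem-frag}. In this proof ``small'' means
``$\eps$-small in $G(\Omega)$''.

No leaf meets all the $E_j$, so the open sets
$M\setminus E_j^{+(r+n+1)}$ cover $M$. By Lemma \ref{lem-split},
$f=f_0\cdots f_q$ with $f_j\in G(O_j)$, where $O_j$ is open and
$\overline O_j\subset O\setminus E_j^{+(n+1)}$. The compact set
$Y_j=\overline O_j^{\,+1}$ lies in $P_j$ and satisfies
$Y_j^{+n}\cap E_j=\emptyset$. Proposition \ref{prop-push} gives a thin
set $K_j$ and a set $U_j$ which is wandering for a small element.

Apply Lemma \ref{lem-fund} to $f_j$, $O_j$ and $K_j$. For each of the
resulting factors we have
$\gamma_i^{-1}a_i\gamma_i\in G(Y_j\setminus K_j)$, so $a_i$ is
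conjugate into $G(U_j)$. We have shown:

\begin{itemize}
\item[$(*)$] $f$ is a product, in some order, of $q+1$ small elements
and of $n(q+1)$ elements each conjugate into a group $G(U)$, where
$U$ is wandering for a small element.
\end{itemize}

By Lemma \ref{lem-frag} and Example \ref{ex-box}, a small element is a
product of $2(2n+2)$ commutators. By Lemma \ref{lem-disp}(ii), each of
the other factors is a product of two. Since $q+1\leq n-2$, the total
is $2(q+1)(3n+2)\leq6n^2$. This proves (i).

For (ii), let $f\in G(M_g)$ and apply $(*)$ to the foliated manifold
$M_g$, with a complete metric of its own. By Lemma \ref{lem-disp}(ii),
$f$ is a product of $(q+1)(8n+1)$ conjugates of small elements and
their inverses. By Lemmas \ref{lem-frag} and \ref{lem-box}, each of
these is a product of at most $8(q+1)(2n+2)$ conjugates of $g^{\pm1}$.
The total is $16(q+1)^2(n+1)(8n+1)\leq128\,n^4$. \qed

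\medskip
\noindent{\bf Proof of Theorem \ref{thm-class}:} (i) Suppose that a
compact set meets every leaf. The construction in Step 1 of Lemma
\ref{lem-box}, with the conditions involving $g$ and $T$ omitted,
gives a finite disjoint union of discs meeting every leaf. Take a
compactly supported field tangent to $\cF$ with no zeros on these
discs, and let $g$ be its time-$t$ map for small $t>0$. Then $M_g=M$,
and $G$ is bounded by \eqref{eq-norm}.

If there is no such compact set, exhaust $M$ by compact sets
$C_1\subset C_2\subset\cdots$. For $f\neq1$ let $\nu(f)$ be the least
$k$ with $M_f\subset\Sat(C_k)$. This is an unbounded norm.

(ii) Suppose that $M_1,\dots,M_k$ are non-empty sets as in the
statement, and fix non-trivial $f_i\in G(M_i)$. For $g\neq1$ the set
$M_g$ meets some $M_i$, and by minimality contains it. By
\eqref{eq-norm}, $\nu(g)\geq\min_i\nu(f_i)/(128\,n^4)$. So no norm is
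fine.

Conversely, suppose that no norm is fine. Then every family of leaves
with dense union has a finite subfamily with dense union. Otherwise,
pass to a countable subfamily $L_1,L_2,\dots$ with dense union. The
formula $\nu(f)=1/\min\{i: L_i\subset M_f\}$ for $f\neq 1$ then
defines a fine norm.

Let $M'$ be the complement of the closure of the union of all nowhere
dense leaves. The leaves in $M'$, together with the nowhere dense
leaves, have dense union. Pass to a finite subfamily and discard its
nowhere dense members. We get leaves $L_1,\dots,L_k\subset M'$ with
dense union. The open saturated sets $M_i=M'\cap\Int\overline{L_i}$
have dense union too. If $L\subset M_i$ is a leaf, then
$\Int\overline L$ is a non-empty open saturated subset of
$\overline{L_i}$, and so it contains $L_i$. Hence $L$ is dense in
$M_i$.

(iii) If $\cF$ is minimal then $M_g=M$ for all $g\neq1$, and Theorem
\ref{thm-main}(ii) applies. If a leaf $L$ is not dense, then
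$G(M\setminus\overline L)$ is a non-trivial proper normal subgroup.
\qed

\medskip
\noindent{\bf Proof of Lemma \ref{lem-fund}:} We proceed in five
steps.

\medskip
\noindent{\sc Step 1: Shears.} A {\it shear} is a compactly supported
diffeomorphism of a box which changes only the coordinate $u_1$. Let
$\pi$ be the projection of the box to $\R^{n-1}$ which forgets $u_1$.
For a shear $s$ and a smooth function $\chi:\R^{n-1}\to[0,1]$, the map
$$s^\chi(y)=y+\chi(\pi(y))\,(s(y)-y)$$
is again a shear. Constant functions $\chi$ show that
$s\in G(\operatorname{supp}s)$.

The group $G(O)$ is generated by shears of boxes contained in $O$.
Indeed, by subdividing time and using Lemma \ref{lem-split}, it is
generated by elements $F$ which are supported in such a box and are
$C^1$-close to the identity there. Let $F_k$ take its first $k$
coordinates from $F$ and leave the others unchanged. These maps are
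diffeomorphisms with $F_0=1$ and $F_p=F$. Each $F_kF_{k-1}^{-1}$ is a
shear after renumbering the coordinates (cf.\ \cite[Lemma 1]{HRT}).

\medskip
\noindent{\sc Step 2: The set dragged by a point.} Consider any
sequence of shears $s_1,\dots,s_N$ of boxes in $O$, with projections
$\pi_i$. Let $Q_i$ be a closed coordinate cube containing the support
of $s_i$. The fibers of $\pi_i|_{Q_i}$ are called the {\it segments}
of $Q_i$. Put $f_i=s_i\cdots s_1$ and $K_i=f_i(K)$, with $f_0=1$.

For $x\in K$ put $T_0(x)=\{x\}$. Let $T_i(x)$ be the union of
$T_{i-1}(x)$ and {\it all segments of $Q_i$ which meet both
$T_{i-1}(x)$ and $K_{i-1}$.} By induction, $f_i(x)\in T_i(x)$, and the
set $\{(x,y):x\in K,\ y\in T_i(x)\}$ is compact. So for compact
$C\subset K$ the set $T_i(C)=\bigcup_{x\in C}T_i(x)$ is compact.

\medskip
\noindent{\sc Step 3: Factorization.} {\it Let
$K=C_1\cup\dots\cup C_m$ with $C_j$ compact, and let $U_j$ be any open
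neighborhood of $T_N(C_j)$. Then}
\begin{equation}\label{eq-factor}
f_N\in G(O\cap U_1)\cdots G(O\cap U_m)\cdot G(O\setminus K)\;.
\end{equation}

We argue by induction on $N$, the case $N=0$ being trivial. Omit the
index $N$ from $s$, $\pi$ and $Q$. Put
$\Pi_j=\pi(Q\cap f_{N-1}(C_j))$ and
$\Pi=\bigcup_j\Pi_j=\pi(Q\cap K_{N-1})$. For $\delta>0$ choose smooth
functions $\chi_j\geq0$, supported in the $\delta$-neighborhood of
$\Pi_j$, whose sum is at most $1$ everywhere and equals $1$ near
$\Pi$. Set
$$b_j=\big(s^{\chi_1+\dots+\chi_{j-1}}\big)^{-1}s^{\chi_1+\dots+\chi_j},
\qquad b=b_1\cdots b_m,\qquad w_j=b_{j+1}\cdots b_m\;.$$
Let $U_j'$ be the $\delta$-neighborhood of $T_{N-1}(C_j)$ in $M$. For
small $\delta$ the following hold.

\begin{itemize}
\item $b_j\in G(O\cap U_j)$. Indeed, $b_j$ is a shear supported in the
segments over $\operatorname{supp}\chi_j$, and the segments over
$\Pi_j$ lie in $T_N(C_j)$.
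\item $w_j(U_j')\subset U_j$. Indeed, $w_j$ moves points only along
segments over the $\delta$-neighborhood of $\Pi$. As $\delta\to0$,
those among them which meet $U_j'$ can accumulate only on segments
meeting both $T_{N-1}(C_j)$ and $K_{N-1}$. These lie in $T_N(C_j)$.
\end{itemize}

The shear $b^{-1}s$ is the identity near $K_{N-1}$. Therefore
$c=f_{N-1}^{-1}b^{-1}sf_{N-1}$ lies in $G(O\setminus K)$, and
$f_N=bf_{N-1}c$. By the induction hypothesis,
$f_{N-1}=a_1'\cdots a_m'c'$ with $a_j'\in G(O\cap U_j')$ and
$c'\in G(O\setminus K)$. Since $w_{j-1}=b_jw_j$ and $w_m=1$, we have
$$f_N=(b_1\,w_1a_1'w_1^{-1})\cdots(b_m\,w_ma_m'w_m^{-1})\cdot c'c\;.$$
The $j$-th bracket lies in $G(O\cap U_j)$. This proves
\eqref{eq-factor}.

\medskip
\noindent{\sc Step 4: Counting dimensions.} Let $\Sigma_i(r,k)$ be
the set of tuples $(y_1,\dots,y_r,z_1,\dots,z_k)\in M^{r+k}$ such that
all the entries lie in one and the same set $T_i(x)$, and
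$z_1,\dots,z_k\in K_i$. We claim that {\it after an arbitrarily small
perturbation of the shears,}
\begin{equation}\label{eq-dim}
\dim\Sigma_i(r,k)\leq n-2+r\qquad\text{for all } i,r,k\;.
\end{equation}

The perturbation is as follows. Write the coordinates in the box of
$s_i$ as $(u_1,u',v)$, and fix a cube $Q_i^+$ containing $Q_i$ in its
interior. For a $C^1$-small smooth map $h:\R^n\to\R^{p-1}$ supported
in $Q_i^+$, put
$$\psi_h(u_1,u',v)=(u_1,\;u'+h(u_1,u',v),\;v)\;.$$
We replace $s_i$, $\pi_i$ and $Q_i$ by $\psi_h^{-1}s_i\psi_h$,
$\pi_i\psi_h$ and $\psi_h^{-1}(Q_i)$. This amounts to changing the
coordinates in the box, so Steps 2 and 3 apply to the new data.

For $i=0$, the set in \eqref{eq-dim} is a diagonal copy of $K$, so the
bound holds. Assume that $s_1,\dots,s_{i-1}$ have been chosen and that
\eqref{eq-dim} holds for $i-1$. We show that it holds for $i$ when $h$
is generic.

First, if $z\in T_i(x)\cap K_i$, then
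$s_i^{-1}(z)\in T_i(x)\cap K_{i-1}$. This is clear for $z\notin Q_i$.
If $z\in Q_i$, its segment contains $s_i^{-1}(z)\in K_{i-1}$ and meets
$T_{i-1}(x)$, so it lies in $T_i(x)$. Thus it suffices to prove the
bound for tuples with
$$y_1,\dots,y_r\in T_i(x),\qquad z_1,\dots,z_k\in T_i(x)\cap K_{i-1}\;.$$

Call an entry of such a tuple {\it old} if it lies in $T_{i-1}(x)$,
and {\it new} otherwise. Let $r_0$ be the number of old $y$'s. A
segment containing a new entry meets both $T_{i-1}(x)$ and $K_{i-1}$.
On each such segment choose one point of $T_{i-1}(x)$ and call it the
{\it anchor}. Let $l$ be the number of anchors outside $K_{i-1}$. On
the segment of each of these $l$ anchors choose in addition a point of
$K_{i-1}$.

List these additional points and the new $z$'s, without repetitions,
as $\zeta_1,\dots,\zeta_t$. Then $t\geq l$. The $\zeta$'s lie in
$K_{i-1}$, and differ from one another and from all the anchors. They
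satisfy
\begin{equation}\label{eq-incidence}
\pi_i\psi_h(\zeta_\alpha)=\pi_i\psi_h(\text{the anchor of the segment of }
\zeta_\alpha),\qquad\alpha=1,\dots,t\;,
\end{equation}
where $\pi_i$ is the unperturbed projection.

There are countably many combinatorial types of such configurations.
Fix one. The old entries and the anchors form a tuple in some
$\Sigma_{i-1}(r_0+l,k')$. So they are parametrized by countably many
manifolds of dimension at most $n-2+r_0+l$. Each $\zeta_\alpha$ runs
over countably many submanifolds of dimension at most $n-2$ transverse
to $\cF$, because $K_{i-1}$ is thin. None of these manifolds depends
on $h$.

Restrict to the open set where the anchors and the $\zeta$'s lie in
$\Int Q_i^+$, and the $\zeta$'s differ from one another and from the
anchors. There the $t(n-1)$ equations \eqref{eq-incidence} are jointly
submersive. Indeed, varying $h$ near $\zeta_\alpha$ changes the
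$u'$-components of the $\alpha$-th equation arbitrarily. Moving
$\zeta_\alpha$ in its submanifold changes the $v$-components
arbitrarily. Neither affects the other equations. So for generic $h$
the solutions have dimension at most
$$(n-2+r_0+l)+t(n-2)-t(n-1)\leq n-2+r_0\;.$$
Each of the $r-r_0$ new $y$'s is determined by its anchor and one real
number. This gives \eqref{eq-dim}.

\medskip
\noindent{\sc Step 5: Conclusion.} Write $f$ as a product of shears by
Step 1, and perturb them as in Step 4. Let $f_N$ be the new product.
Scaling all the perturbations $h$ linearly to zero joins $f_N$ to $f$
in $G(O)$. So $e=ff_N^{-1}$ is $\eps$-small in $G(O)$, provided the
perturbations are small enough.

Put $m=n-1$. Let $\gamma_1,\dots,\gamma_m$ be the time-one maps of
generic small vector fields tangent to $\cF$, supported in a compact
neighborhood of $K$. Consider the equations
$$y_j=\gamma_j(\zeta_j),\qquad j=1,\dots,m\;,$$
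where $(y_1,\dots,y_m)$ runs over the manifolds parametrizing
$\Sigma_N(m,0)$, and each $\zeta_j$ runs over the submanifolds
covering $K$, intersected with the interior of that neighborhood.
These $mn$ equations are jointly submersive, as the submanifolds are
transverse to $\cF$. By \eqref{eq-dim}, the number of unknowns is at
most
$$(n-2+m)+m(n-2)=mn-1\;.$$
So there are no solutions. In other words, each set $T_N(x)$ misses at
least one of $\gamma_1(K),\dots,\gamma_m(K)$.

By the compactness in Step 2, the sets
$\{x\in K:T_N(x)\cap\gamma_j(K)=\emptyset\}$ are open in $K$. They
cover $K$, so they contain compact sets $C_j$ which still cover $K$.
Apply \eqref{eq-factor} with $U_j=M\setminus\gamma_j(K)$, and put
$\gamma_n=1$. We get $f_N=a_1\cdots a_n$ with
$a_j\in G(O\setminus\gamma_j(K))$, as required. \qed

\end{document}
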